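\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mth}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\bfP}{\mathbf P}
\newcommand{\bfE}{\mathbf E}
\newcommand{\Qeff}{Q^{\,\mathrm{eff}}}
\newcommand{\calK}{\mathcal K}
\newcommand{\calG}{\mathcal G}
\newcommand{\calE}{\mathcal E}
\newcommand{\calV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dive}{\operatorname{div}}

\begin{document}

\title[Multiplicative chaos and the Coulomb gas]{A multiplicative chaos theorem for the planar Coulomb gas in an external field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p_n$ be the characteristic polynomial of a planar Coulomb gas at inverse temperature $\beta$, normalized so that $\beta=1$ is the determinantal case. For every $\beta<2$ we prove that $|p_n|^{2\beta}$, without any regularization, converges to a Gaussian multiplicative chaos on the droplet.

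This determines the limit of the conditional law of one particle given all the others, that is, of the random weighted Lagrange polynomial. The range of temperatures is sharp. At $\beta=2$ a resampled particle moves a distance $n^{-t/2+o(1)}$, where $t$ follows the arcsine law.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

We consider $n$ points in $\C$ with joint law
\begin{equation}\label{gibbs}
d\bfP_n=\frac1{Z_n}\prod_{i<l}|\zeta_i-\zeta_l|^{2\beta}\prod_{i=1}^n e^{-\beta nQ(\zeta_i)}\,dA(\zeta_i),
\end{equation}
where $dA$ is area measure divided by $\pi$ and $\beta>0$ is fixed. For $\beta=1$ these are the eigenvalues of a random normal matrix. We abbreviate
$$b=2\beta .$$

Write $U^\nu(z)=\int\log\frac1{|z-w|}\,d\nu(w)$. Let $\sigma$ be the equilibrium measure in the field $Q$, and let $S$ be its support, the \emph{droplet}. After adding a constant to $Q$, the effective potential $\Qeff=Q+2U^\sigma$ vanishes on $S$. We make the following assumptions.

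\begin{enumerate}[label=(\roman*)]
\item $Q$ is $C^\infty$-smooth and $\liminf_{\zeta\to\infty}Q(\zeta)/\log|\zeta|^2>1$.
\item $S$ is the closure of a Jordan domain with $C^\infty$ boundary, and $\partial\bar\partial Q>0$ on $S$.
\item $\Qeff>0$ outside $S$.
\end{enumerate}

Then $d\sigma=\partial\bar\partial Q\cdot\mathbf 1_S\,dA$. We denote the logarithmic capacity of $S$ by $\kappa$.

\smallskip

Ameur \cite{A} proved that the gas stays very close to $S$. His argument rests on the weighted Lagrange polynomial
$$\ell_n(\zeta)=e^{-n(Q(\zeta)-Q(\zeta_n))/2}\prod_{i<n}\frac{\zeta-\zeta_i}{\zeta_n-\zeta_i}$$
and on the fact that
$$\Pi_n=\frac{|\ell_n|^{2\beta}\,dA}{\int|\ell_n|^{2\beta}\,dA}$$
is the conditional law of $\zeta_n$ given the other particles. We shall find the limit of this random measure. To do so we must exponentiate the logarithm of the characteristic polynomial $p_n(\zeta)=\prod_1^n(\zeta-\zeta_i)$.

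That logarithm converges to a Gaussian field \cite{RV,AHM,LS,BBNY}. More precisely, $b\log|p_n|$, after a deterministic centering, converges in $\Int S$ to the centered Gaussian distribution $h$ with covariance
$$R(x,y)=R_x(y)=b\log\frac{\kappa}{|x-y|}.$$
For $b<4$ the \emph{Gaussian multiplicative chaos}
$$N=\,:\!e^{h}\!:\sigma$$
is a measurable function of $h$. Almost surely it is a finite, non-zero measure without atoms. For $F\ge0$ it satisfies
\begin{equation}\label{root}
\bfE\int F(h,N,x)\,N(dx)=\bfE\int F(h+R_x,e^{R_x}N,x)\,\sigma(dx).
\end{equation}
See \cite{K,Be,Sh} for these facts.

Lambert, Lebl\'e and Zeitouni \cite{LLZ} obtained a chaos limit for a \emph{regularized} version of $\log|p_n|$ when $Q$ is quadratic, and they expect the regularization to be unnecessary. For $\beta=1$ this was proved in \cite{BDHK}. For other temperatures, the difficulty is that $|p_n|$ depends on the microscopic arrangement of the particles, about which little is known. We remove the regularization for the exponent $2\beta$, at every temperature where this exponent is subcritical.

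\begin{mth}\label{T1}
Assume {\rm(i)--(iii)} and $0<\beta<2$. Then
$$\frac{|p_n|^{2\beta}e^{-\beta nQ}\,dA}{\bfE_n\int|p_n|^{2\beta}e^{-\beta nQ}\,dA}\longrightarrow N$$
in law, for the weak topology on finite measures on $\C$. The convergence is joint with that of the centered field $b\log|p_n|$ to $h$.
\end{mth}

Our second theorem describes the Lagrange polynomial, also at the critical temperature.

\begin{mth}\label{T2}
Assume {\rm(i)--(iii)}.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $\beta<2$, then $(\zeta_n,\Pi_n)$ converges in law to
$$\left(x,\ \frac{|y-x|^{-2\beta}\,N(dy)}{\int|y-x|^{-2\beta}\,N(dy)}\right),$$
where $x$ has law $\sigma$ and is independent of $N$.
\item If $\beta=2$ and $\zeta^*$ is drawn from $\Pi_n$, then for $0\le t\le1$
$$\lim_{n\to\infty}\bfP\left(|\zeta^*-\zeta_n|\ge n^{-t/2}\right)=\frac2\pi\arcsin\sqrt t .$$
\end{enumerate}
\end{mth}

So for $\beta<2$, a particle which is removed and put back according to its conditional law travels a macroscopic distance, to a point chosen by the chaos.

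For $k$ near $n$, let $\bfP_k$ and $Z_k$ be the law and the partition function of $k$ particles in the \emph{same} field $nQ$. Let $\bfP_n'$ be the law of $(\zeta_1,\ldots,\zeta_{n-1})$ under $\bfP_n$.

\begin{mth}\label{T3}
Assume {\rm(i)--(iii)}. If $\beta<2$, then $Z_{n+1}Z_{n-1}/Z_n^2\to\kappa^{2\beta}$. Moreover, $\bfP_n'$ and $\bfP_{n-1}$ are mutually contiguous, and their total variation distance tends to $\frac12\bfE|N(\C)-1|$. If $\beta=2$, that distance tends to $1$.
\end{mth}

These results do not settle the whole question raised in \cite{LLZ}, since exponents other than $2\beta$ are not covered. The change at $\beta=2$ concerns conditional laws. We do not claim that it is a thermodynamic phase transition.

\subsection*{Plan of this paper}
The starting point is that the measure in Theorem \ref{T1} obeys an exact finite-$n$ version of \eqref{root}. Section \ref{prep} records this identity together with some background. In Section \ref{cov} we show that, near most points, the field has Gaussian exponential moments up to bounded factors, all the way down to the microscopic scale. Section \ref{tag} transfers this to the neighbourhood of a particle. The theorems are proved in Section \ref{proofs}, and Section \ref{rem} compares them with earlier work.

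\section{Preparation}\label{prep}

From now on $\beta\le2$ and $k=n+j$, where $j$ is a fixed integer. Constants may depend on $Q$, $\beta$ and $j$. Integrals with no measure indicated are with respect to area $dz$, and $\rho$ is the density of $\sigma$ with respect to $dz$. We write $D(x,r)$ for a disc and $\nu(f)=\int f\,d\nu$.

\subsection{An exact identity}
For a configuration $X=(\zeta_1,\ldots,\zeta_k)$, put
$$p_X=\prod_i(\,\cdot-\zeta_i),\qquad \lambda_k=\frac{Z_{k+1}}{Z_k},\qquad M_X=\lambda_k^{-1}|p_X|^be^{-\beta nQ}\,dA .$$
Let $\zeta$ be the last point of $X$, and let $X'$ consist of the other points. It is immediate from \eqref{gibbs} that
\begin{equation}\label{palm}
\bfE_k\int F(X,x)\,M_X(dx)=\bfE_{k+1}F(X',\zeta),\qquad F\ge0 .
\end{equation}
This is a form of the identity for Lagrange polynomials in \cite[Section 2]{A}. If $X$ has $k$ points, then
\begin{equation}\label{div}
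M_{X'}=\frac{\lambda_k}{\lambda_{k-1}}\,|\cdot-\zeta|^{-b}M_X .
\end{equation}
For $k=n$, $M_X$ is the measure in Theorem \ref{T1}, and $\Pi_n=M_{X'}/M_{X'}(\C)$.

\subsection{Linear statistics}
Put $\omega=\omega_X=\sum_i\delta_{\zeta_i}-k\sigma$. Let $f^S$ be the function which equals $f$ on $S$ and is bounded and harmonic outside, and set
$$V(f,g)=\frac1{2\pi b}\int\nabla f^S\cdot\nabla g^S .$$
We call the gas of $k$ particles in the field $kQ$ the \emph{standard gas}. Lebl\'e and Serfaty \cite[Theorem 1 and its proof]{LS} show that for this gas
\begin{equation}\label{clt}
\bfE\,e^{\omega(f)}\to e^{m(f)+V(f,f)/2},\qquad f\in C_c^\infty(\C),
\end{equation}
where $m$ is a linear functional.

Let $\varpi$ be the harmonic measure of $S$ at infinity, so that $U^\varpi=-\log\kappa$ on $S$. If $\nu$ is supported in $S$ and has Lipschitz potential, then $(U^\nu)^S=U^{\nu-\nu(1)\varpi}+\mathrm{const}$. Hence
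\begin{equation}\label{green}
b\,V(f,U^\nu)=\nu(f)-\nu(1)\,\varpi(f).
\end{equation}

\begin{lem}\label{lap}
Let $\Omega$ be a bounded neighbourhood of $S$, and let $f$ be smooth near $\overline\Omega$. Then $\bfP_k(X\subset\Omega)\to1$ and
$$\bfE_k\big[e^{\sum f(\zeta_i)};X\subset\Omega\big]=\exp\big(n\sigma(f)+j\varpi(f)+m(f)+\tfrac12V(f,f)+o(1)\big).$$
Events whose probability tends to zero for the standard gas have the same property under $\bfP_k$.
\end{lem}

\begin{proof}
We apply the weighted maximum principle and the sub-mean value estimate of \cite[Section 2.2]{A} to $p_{X'}$. They bound the conditional density of $\zeta$ given $X'$ by $Cn\exp(-\beta n\Qeff-2\beta jU^\sigma)$. Outside $\Omega$ we have $\Qeff(z)\ge c\log(2+|z|)$, so $\bfP_k(X\not\subset\Omega)\to0$.

On $\{X\subset\Omega\}$, the density of $\bfP_k$ with respect to the standard gas is proportional to $e^{\beta j\omega(Q)}$. There we may replace $Q$ and $f$ by functions in $C_c^\infty$. By \eqref{clt} the density is bounded in $L^2$ on this event, which gives the last assertion. The formula follows from \eqref{clt} and the Cauchy--Schwarz inequality, because $\beta V(Q,f)=\varpi(f)-\sigma(f)$ by \eqref{green}.
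\end{proof}

For $\xi\in C_c^\infty(\Int S)$ define
$$h_X(\xi)=\int\big(b\log|p_X|-\beta nQ-bj\log\kappa\big)\,\xi+b\,m(U^\xi).$$
This equals $-b\,[\sum U^\xi(\zeta_i)-n\sigma(U^\xi)-j\varpi(U^\xi)-m(U^\xi)]$. We view $h_X$ and $h$ as random sequences, indexed by a countable dense family of test functions. Lemma \ref{lap} and \eqref{green} show that, for every $j$,
\begin{equation}\label{field}
h_X\to h\ \text{ in law under }\bfP_k,\qquad\text{and}\qquad h_{X'}=h_X+R_\zeta .
\end{equation}

\subsection{An inequality for partition functions}
We use the following facts about Lorentzian polynomials, from Br\"and\'en and Huh \cite[Sections 2 and 3]{BH}.
\begin{itemize}
\item Homogeneous stable polynomials with non-negative coefficients are Lorentzian.
\item The class is closed under products, partial derivatives and non-negative linear substitutions.
\item Raising all coefficients of a multi-affine Lorentzian polynomial to a power in $(0,1]$ gives a Lorentzian polynomial (see also \cite{ALOV}).
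\item A Lorentzian quadratic form has at most one positive eigenvalue.
\end{itemize}
The next lemma follows by contracting such a polynomial with its dual, an operation studied in \cite{RSW}.

\begin{lem}\label{ptol}
Let $\mu$ be a finite positive measure of compact support, and let $y,y'\in\C$. Put $\calV(X)=\prod_{i<l}|\zeta_i-\zeta_l|$ and $I_k(F)=\frac1{k!}\int F\,\calV^b\,d\mu^{\otimes k}$. Define
\begin{gather*}
\alpha_{00}=I_{k+2}(1),\qquad \alpha_{11}=|y-y'|^b\,I_k\big(|p_X(y)p_X(y')|^b\big),\\
\alpha_{10}=I_{k+1}\big(|p_X(y)|^b\big),\qquad\alpha_{01}=I_{k+1}\big(|p_X(y')|^b\big),\\
\alpha=I_{k+1}\big(|p_X(y)p_X(y')|^\beta\big).
\end{gather*}
If $\beta\le2$, then $\sqrt{\alpha_{00}\alpha_{11}}\le\sqrt{\alpha_{10}\alpha_{01}}+\alpha$.
\end{lem}

\begin{proof}
By approximation, we may assume that $\mu$ has masses $\mu_z>0$ on a finite set $E$ not containing $y,y'$, and that $y\ne y'$. Put $E_1=E\cup\{y,y'\}$ and $\mu_y=\mu_{y'}=1$. Below, $B$ runs over the subsets of $E_1$ with $k+2$ elements, and $x^B=\prod_{z\in B}x_z$.

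By the Cauchy--Binet formula, $\sum\calV(B)^2x^B$ is the determinant of a linear combination of positive semi-definite matrices. So it is stable, and so is its inversion $\sum\calV(B)^2x^{E_1\setminus B}$. Raise the coefficients to the power $\beta/2\le1$ and rescale the variables. With $c_B=\calV(B)^\beta\prod_{z\in B}\mu_z^{1/2}$, we find that $\sum c_Bx^B$ and $\sum c_Bx^{E_1\setminus B}$ are Lorentzian.

Rename $x_y,x_{y'}$ as $u,u'$ in the first polynomial and as $v,v'$ in the second. Multiply the two polynomials, apply $\prod_{z\in E}\partial/\partial x_z$, and set $x=0$. A pair of sets contributes only if the two sets agree on $E$. The result is the Lorentzian form
$$\alpha_{11}uu'+\alpha_{00}vv'+\alpha_{10}uv'+\alpha_{01}u'v+\alpha(uv+u'v').$$
Its Hessian has zero trace and at most one positive eigenvalue, so its determinant is $\le0$. With $s=\sqrt{\alpha_{00}\alpha_{11}}$ and $t=\sqrt{\alpha_{10}\alpha_{01}}$, the determinant is
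$$(s+t+\alpha)(s-t+\alpha)(s+t-\alpha)(s-t-\alpha).$$
It would be positive if $s>t+\alpha$.
\end{proof}

\begin{lem}\label{ratio}
$\limsup_{n\to\infty}\lambda_{k+1}/\lambda_k\le\kappa^b$.
\end{lem}

\begin{proof}
Take distinct points $y,y'\notin S$, and choose $\Omega$ with $y,y'\notin\overline\Omega$. Put $f=\log|\cdot-y|$ and $f'=\log|\cdot-y'|$. Let $\mathsf G$ be the Green function of the exterior of $S$. On $S$, the functions $-f$ and $-f'$ agree, up to constants, with the potentials of the harmonic measures at $y$ and $y'$. Using \eqref{green} we get
$$\varpi(f)=\log\kappa+\mathsf G(y,\infty),$$
$$bV(f,f')=\log\frac\kappa{|y-y'|}-\mathsf G(y,y')+\mathsf G(y,\infty)+\mathsf G(y',\infty).$$
Use Lemma \ref{ptol} with $\mu=\mathbf 1_\Omega e^{-\beta nQ}dA$, and evaluate each term by Lemma \ref{lap}. This gives
$$\frac{\alpha_{00}\alpha_{11}}{\alpha_{10}\alpha_{01}}=(1+o(1))\frac{\lambda_{k+1}}{\lambda_k}\,\kappa^{-b}e^{-b\mathsf G(y,y')},\qquad
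\frac{\alpha^2}{\alpha_{10}\alpha_{01}}\to e^{-\beta^2V(f-f',f-f')}.$$
After letting $n\to\infty$, let $y$ and $y'$ tend to two different points of $\partial S$. Then $\mathsf G(y,y')\to0$ and $V(f,f')$ stays bounded, while $V(f,f)$ and $V(f',f')$ tend to infinity. The lemma follows.
\end{proof}

\subsection{Energy and stress}
This subsection is a version of the electric formalism of \cite{SS,LS}. Let $\eta=\Lambda n^{-1/2}$, where $\Lambda$ is a large constant to be fixed in Section \ref{cov}. Let $\chi$ be a smooth radial probability density supported in $\{\frac12\le|z|\le1\}$, and let $\chi_r=r^{-2}\chi(\cdot/r)$. Put
$$\Phi=\log|\cdot|*\chi_\eta*\omega,\qquad\bar\omega=\sum_i\delta_{\zeta_i}+k\sigma,\qquad a=a_X=|\nabla\Phi|+\eta^{-1}\bar\omega(D(\cdot,3\eta)).$$
Write $u^*(z)=\sup_{D(z,5\eta)}|u|$. For compactly supported Lipschitz functions $u$,
\begin{equation}\label{basic}
\bar\omega(|u|)\le C\eta^{-1}\int a\,u^*,\qquad|\omega(u)|\le C\int a\,|\nabla u|^* .
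\end{equation}
The first bound follows by averaging over discs of radius $3\eta$. For the second, use $\omega(u*\chi_\eta)=-\frac1{2\pi}\int\nabla u\cdot\nabla\Phi$, and estimate $u-u*\chi_\eta$ as in the first.

Split $\log\frac1{|z|}=\mathsf g_0+\mathsf g_1$, where $\mathsf g_0=\log\frac1{|\cdot|}*\chi_\eta*\chi_\eta$. Then $\mathsf g_1\ge0$ is supported in $\overline{D(0,2\eta)}$, and $|z||\nabla\mathsf g_1|\le C$. Let
$$\calE(\omega)=\iint_{z\ne w}\log\frac1{|z-w|}\,d\omega\,d\omega .$$
The density of $\bfP_k$ is proportional to $e^{-\beta H}$, where
\begin{equation}\label{split}
H=\calE(\omega)+k\sum_i\Qeff(\zeta_i)-j\sum_iQ(\zeta_i).
\end{equation}

\begin{lem}\label{energy}
The variables $n^{-1}\int a^2$ are tight under $\bfP_k$.
\end{lem}

\begin{proof}
We have
$$\calE(\omega)\ge\frac1{2\pi}\int|\nabla\Phi|^2-k\,\mathsf g_0(0)+\sum_{i\ne l}\mathsf g_1(\zeta_i-\zeta_l)-Cn .$$
Here $\mathsf g_0(0)=\frac12\log k+O(1)$, and $\mathsf g_1\ge1$ on $D(0,c\eta)$. Thus $\calE(\omega)+\frac k2\log k\ge c\int a^2-Cn$.

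By \cite[Theorem 1]{SS}, $\int e^{-\beta H}dA^{\otimes k}=\exp(\frac\beta2k\log k+O(k))$ for the standard gas. Since $\int e^{-\beta k\Qeff}dA\le C$, the event $\calE(\omega)+\frac k2\log k>uk$ has probability at most $e^{(C-\beta u)k}$ for that gas. Now apply Lemma \ref{lap}.
\end{proof}

We identify vector fields with complex-valued functions.

\begin{lem}\label{stress}
There is a matrix-valued function $T=T_X$ with $|T|\le Ca^2$ such that, for $\psi\in C_c^2$,
$$-\iint_{z\ne w}\re\frac{\psi(z)-\psi(w)}{z-w}\,d\omega\,d\omega=\int\nabla\psi:T+O\Big(\eta\int a^2|\nabla^2\psi|^*\Big).$$
If one point $y\in S$ is added to $X$ or removed from it, then $a$ changes by $O(e_y)$ and $T$ changes by $O(ae_y+e_y^2)$, where $e_y=(|\cdot-y|+\eta)^{-1}$.
\end{lem}

\begin{proof}
The left side equals $\iint_{z\neq w}(\psi(z)-\psi(w))\cdot\nabla(\mathsf g_0+\mathsf g_1)(z-w)\,d\omega\,d\omega$. The part with $\mathsf g_0$ is $-2\int\nabla\Phi\cdot\chi_\eta*(\psi\omega)$, and $\dive\nabla\Phi=2\pi\chi_\eta*\omega$. Expand $\psi$ to first order in both parts, and integrate by parts. This gives the formula, with
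\begin{align*}
T(x)={}&\frac1\pi\Big(\nabla\Phi\otimes\nabla\Phi-\frac12|\nabla\Phi|^2I\Big)(x)-2\nabla\Phi(x)\otimes\int(w-x)\chi_\eta(x-w)\,d\omega(w)\\
&+\iint_{z\ne w}\chi_\eta(x-z)\,\nabla\mathsf g_1(z-w)\otimes(z-w)\,d\omega(z)\,d\omega(w).
\end{align*}
This is a quadratic form in $\omega$. The associated bilinear form is bounded by a constant times the product of the corresponding functions $a$. For $\delta_y-\sigma$, that function is $O(e_y)$.
\end{proof}

\section{A change of variables at typical points}\label{cov}

Fix a small $r_0>0$. Let $S_0$ and $S_1$ be the sets of points at distance at least $10r_0$ and $8r_0$, respectively, from $\C\setminus S$. Constants may now depend on $r_0$. For $\eta\le r\le r_0$ and $x\in S_1$, put
$$f_r=\log|\cdot|*(\chi_r-\chi_{r_0}),\qquad f_{r,x}=f_r(\cdot-x),\qquad Y_r(x)=Y_r(x;X)=\omega(f_{r,x}).$$
The function $f_r$ vanishes outside $D(0,r_0)$, is constant on $D(0,r/2)$, and satisfies $|\nabla^if_r(z)|\le C_i(|z|+r)^{-i}$ for $i\ge1$. Moreover,
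\begin{equation}\label{var}
V(f_{r,x},f_{s,x})=\frac1b\log\frac{r_0}{\max(r,s)}+O(1),
\end{equation}
and
\begin{equation}\label{remove}
Y_r(x;X')=Y_r(x;X)+\log\frac1r+O(1)\qquad\text{if }|\zeta-x|\le r .
\end{equation}

\subsection{Good points}
For $x\in S_1$ define
$$\calK_X(x)=\frac1n\sup_{s\ge\eta}\frac1{s^2}\int_{D(x,s)}a^2+\frac1n\sup_{\eta\le r\le r_0}\Big|\int\nabla^2f_{r,x}:\frac T\rho\Big| .$$

\begin{lem}\label{good}
The area of $\{x\in S_1:\calK_X(x)>K\}$ is at most $\frac C{Kn}\int a^2$. Adding or removing one point of $S$ replaces $\calK_X$ by at most $C(1+\calK_X)$.
\end{lem}

\begin{proof}
The first supremum is dominated by the Hardy--Littlewood maximal function of $a^2$. The kernel $\nabla^2f_r$ differs from the Calder\'on--Zygmund kernel $\nabla^2\log|z|$, truncated to $r\le|z|\le r_0$, by $O(r^{-2}\mathbf 1_{D(0,r)}+r_0^{-2}\mathbf 1_{D(0,r_0)})$. So the first assertion follows from the weak $(1,1)$ inequalities for the maximal function and for maximal singular integrals \cite[Chapters I and II]{St}.

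For the second, note that $\int_{D(x,s)}e_y^2\le C\log(2+s/\eta)$. This controls the change in the first supremum. By Lemma \ref{stress} and Cauchy--Schwarz, the dyadic region $|z-x|+\eta\asymp s$ changes the second term by at most $C(1+\calK_X(x))\frac\eta s\log(2+\frac s\eta)$. This is summable over dyadic $s\ge\eta$.
\end{proof}

If $\calK_X(x)\le K$, then for all $s\ge\eta$
\begin{equation}\label{local}
\int_{D(x,s)}a^2\le Kns^2,\qquad\int_{D(x,s)}a\le\frac{C_Ks^2}{\eta},\qquad\bar\omega(D(x,s))\le C_Kns^2 .
\end{equation}

\subsection{The main estimate}
Changes of variables of the following kind go back to Johansson \cite{J}, and were developed in the plane in \cite{LS,BBNY,LLZ}. The point here is that, at a good point, the errors from all scales add up to a bounded quantity.

\begin{prop}\label{key}
Let $f=\sum_it_if_{s_i,x_i}$, where $x,x_i\in S_1$, $\eta\le s_i\le r_0$, $|x_i-x|\le2s_i$ and $\tau=\sum|t_i|\le10$. There are a diffeomorphism $\Psi$ of $\C$, fixing every zero of $\nabla f$, and a function $J>0$ such that
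\begin{equation}\label{change}
\bfE_kF(X)=\bfE_k[F(\Psi X)J(X)],\qquad F\ge0 .
\end{equation}
On the event $E_K$ that $\calK_X\le K$ at $x$ and at all the $x_i$, we have
\begin{align}
\log J(X)&=\omega(f)-\tfrac12V(f,f)+O_K(\tau),\label{jac}\\
Y_r(x;\Psi X)&=Y_r(x;X)-V(f,f_{r,x})+O_K(\tau),\qquad\eta\le r\le r_0 .\label{shift}
\end{align}
In particular,
\begin{equation}\label{gauss}
\bfE_k\big[e^{\omega(f)};E_K\big]\le C_K\,e^{V(f,f)/2}.
\end{equation}
\end{prop}

\begin{proof}
Put $d(z)=|z-x|+\eta$. The function $f$ is supported in $\overline{D(x,3r_0)}$, and $|\nabla^if|\le C\tau d^{-i}$ for $i\ge1$. Let $\nu=\dive\nabla f/(2\pi b)$, so that $U^\nu=-f/b$.

Fix $\Lambda$ so large that $|\nu|\le k\rho/2$, and let $\Psi$ be the time-one flow of
$$v_s=-\frac{\nabla f}{2\pi b\,(k\rho+s\nu)},\qquad0\le s\le1 .$$
By the continuity equation, $\Psi_*(k\sigma)=k\sigma+\nu$. For $i\le3$ we have $|\nabla^iv_s|\le C\tau n^{-1}d^{-1-i}$ and $|\nabla^i(v_s-v_0)|\le C\tau n^{-2}d^{-3-i}$. Taking $\Lambda$ larger if necessary, we conclude that $\psi=\Psi-\mathrm{id}$ satisfies $|\nabla\psi|\le\frac12$ and
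\begin{equation}\label{psi}
|\nabla^i\psi|\le C\tau n^{-1}d^{-1-i},\qquad|\nabla^i(\psi-v_0)|\le C\tau n^{-2}d^{-3-i},\qquad i\le2 .
\end{equation}
The identity \eqref{change} holds with
$$J=e^{-\beta(H(\Psi X)-H(X))}\prod_i\det D\Psi(\zeta_i).$$
We now work on $E_K$, and use \eqref{local} on dyadic annuli about $x$ without further comment.

\smallskip

\emph{One-particle terms.} The term with $\Qeff$ in \eqref{split} is unchanged by $\Psi$. The term with $Q$ changes by $O(\bar\omega(|\psi|))=O_K(\tau)$. Since $\det D\Psi=k\rho/((k\rho+\nu)\circ\Psi)$ on $S$, we have
$$|\log\det D\Psi|\le C|\psi|+C|\nu\circ\Psi|/n .$$
The density $\nu$ is a sum of terms of size $|t_i|s^{-2}$ supported in $\overline{D(x,3s)}$, where $s=s_i$ or $s=r_0$. So the Jacobians also contribute $O_K(\tau)$.

\smallskip

\emph{The main term.} We have $\omega_{\Psi X}=\Psi_*\omega+\nu$. With $q(z,w)=(\psi(z)-\psi(w))/(z-w)$, it follows that
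$$-\beta\big(\calE(\omega_{\Psi X})-\calE(\omega)\big)=\omega(f\circ\Psi)-\tfrac12V(f,f)+\beta\iint_{z\ne w}\log|1+q|\,d\omega\,d\omega .$$
For $u=f$ or $u=f_{r,x}$, we have $|\nabla(u\circ\Psi-u)|\le C\tau n^{-1}d^{-3}$. So $\omega(u\circ\Psi)=\omega(u)+O_K(\tau)$ by \eqref{basic}. Since $\nu(u)=-V(f,u)$, this proves \eqref{shift}. For \eqref{jac} it remains to show that the double integral is $O_K(\tau)$.

\smallskip

\emph{The part linear in $q$.} By \eqref{psi}, on $D(x,4r_0)$,
$$\nabla\psi=-\frac{\nabla^2f}{2\pi bk\rho}+O\big(\tau n^{-1}d^{-1}+\tau n^{-2}d^{-4}\big).$$
Apply Lemma \ref{stress}. The leading term contributes $O_K(\tau)$, because $\calK_X(x_i)\le K$. The other terms are at most
$$\frac{C\tau}n\int_{D(x,4r_0)}a^2\big(d^{-1}+\eta d^{-3}\big)\le C_K\tau .$$

\smallskip

\emph{The remainder.} Let $\theta=\log|1+q|-\re q$. Considering separately the cases $|z-w|\le d(z)/2$ and $|z-w|>d(z)/2$, we get from \eqref{psi}
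$$|\theta|\le\frac{C\tau^2}{(n\,d(z)d(w))^2},\qquad|\nabla_z\theta|\le\frac{C\tau^2}{(n\,d(z)d(w))^2\min(|z-w|,d(z))}.$$
Use a Lipschitz dyadic partition of unity to split $\theta$ into pieces supported where $d(z)\asymp s$ and $d(w)\asymp s'$. By symmetry we may assume $\eta\le s'\le s$. Split each piece again by a Lipschitz cut-off at $|z-w|\asymp\ell$, where $\ell=\eta^{1/3}s^{2/3}$.

The part with $|z-w|\le2\ell$ occurs only when $s'\asymp s$. Cover the plane by squares of side $\eta$ and use Cauchy--Schwarz. The $\bar\omega\otimes\bar\omega$-measure of the support of this part is then seen to be at most
$$C(\ell/\eta)^2\int_{D(x,Cs)}a^2\le C_K(\ell/\eta)^2ns^2 .$$
So this part contributes at most $C_K\tau^2(\ell/s)^2$.

The part with $|z-w|\ge\ell$ has $z$-gradient at most $C\tau^2(nss')^{-2}\ell^{-1}$. Use the second bound in \eqref{basic} in the variable $z$, and then integrate against $\bar\omega$ in $w$. The contribution is at most
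$$C_K\tau^2\,\frac{1}{(nss')^2\ell}\cdot\frac{s^2}\eta\cdot ns'^2\le C_K\tau^2\,\frac\eta\ell .$$

Both $(\ell/s)^2$ and $\eta/\ell$ equal $(\eta/s)^{2/3}$. For each $s$ there are $O(\log(2s/\eta))$ values of $s'$, so the sum over all pieces is $O_K(\tau)$. This proves \eqref{jac}. Finally, \eqref{gauss} follows from $\bfE_kJ=1$.
\end{proof}

\section{The gas seen from one particle}\label{tag}

Let $X$ have law $\bfP_k$, and let $x$ be uniform in $D(\zeta,\eta)$, where $\zeta$ is the last particle. We write $\bfP$ for the joint law, and put
$$\calG=\{x\in S_0,\ \calK_X(x)\le K\}.$$

Given the unordered configuration, the density of $x$ at a point $z$ is the number of particles in $D(z,\eta)$ divided by $k\pi\eta^2$. This is at most $C\eta\,a(z)$. By Lemma \ref{good} and Cauchy--Schwarz, the conditional probability that $x\in S_0$ and $\calK_X(x)>K$ is at most $CK^{-1/2}n^{-1}\int a^2$. Also $\bfP(x\in S_0)\to\sigma(S_0)$. Using Lemma \ref{energy} and \eqref{local}, we obtain two facts.

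\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} For large $n$, $\bfP(\calG\mid x\in S_0)$ is close to $1$ if $K$ is large, and $\bfP(x\in S_0)$ is close to $1$ if $r_0$ is small.
\item\label{G2} On $\calG$, the joint law of $x$ and the unordered configuration is dominated by $C_K\,dx\otimes\bfP_k$.
\end{enumerate}

Let $r_i=r_0e^{-i}$, and let $L=\frac12\log n+O(1)$ be the last index with $r_L\ge4\eta$. On $\{x\in S_0\}$ put
$$W_i=b\,Y_{r_i}(x),\qquad0\le i\le L .$$
By \ref{G2}, \eqref{gauss} and \eqref{var},
\begin{equation}\label{incr}
\bfE\big[e^{t(W_i-W_l)};\calG\big]\le C_Ke^{bt^2|i-l|/2},\qquad|t|\le1 .
\end{equation}
Let $B_n$ be the piecewise linear function on $[0,1]$ with $B_n(i/L)=W_i/\sqrt{bL}$.

\begin{lem}\label{bm}
Conditionally on $x\in S_0$, the process $B_n$ converges in law to standard Brownian motion.
\end{lem}

\begin{proof}
Taking $t=\pm|i-l|^{-1/2}$ in \eqref{incr}, we get $\bfE[|W_i-W_l|^4;\calG]\le C_K|i-l|^2$. Together with \ref{G1}, this gives tightness.

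Fix $0<t_1<\dots<t_p\le1$, let $\Sigma=(\min(t_i,t_l))_{i,l}$, and let $\mu$ be a subsequential limit law of $(B_n(t_i))_i$. For $\theta\in\mathbb R^p$, apply Proposition \ref{key} with
$$f=\sqrt{b/L}\,\sum_i\theta_if_{s_i,x},\qquad s_i=r_{\lfloor t_iL\rfloor}.$$
Here $\tau\to0$. The map $\Psi$ fixes $D(x,\eta)$ pointwise, so for each $x$ we may include the factor $\mathbf 1_{|\zeta-x|<\eta}$ on both sides of \eqref{change}.

Integrate over $x\in S_0$ and restrict the right side to $\calG$. Let $n\to\infty$ and then $K\to\infty$. For continuous $F\ge0$ of compact support, we get
$$\int F\,d\mu\ge\int F(y-\Sigma\theta)\,e^{\theta\cdot y-\theta\cdot\Sigma\theta/2}\,d\mu(y).$$
So the measure $e^{y\cdot\Sigma^{-1}y/2}d\mu(y)$ dominates all its translates. It is therefore translation invariant, and $\mu$ is the centered Gaussian law with covariance $\Sigma$.
\end{proof}

Let $A_i=D(x,r_i)\setminus D(x,r_{i+1})$ for $i<L$, let $A_L=D(x,r_L)$, and let $A_{\rm out}=\C\setminus D(x,r_0)$. The next lemma compares the mass of $M_{X'}$ at scale $r_i$ with
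$$w_i=r_i^{2-\beta}e^{W_i}.$$

\begin{lem}\label{mass}
We have
\begin{equation}\label{upper}
\bfE\big[M_{X'}(A_i)/w_i;\calG\big]\le C_K\quad(0\le i\le L),\qquad\bfE\big[M_{X'}(A_{\rm out})\big]\le C,
\end{equation}
and
\begin{equation}\label{lower}
\lim_{\delta\to0}\,\limsup_{n\to\infty}\,\max_i\,\bfP\big(M_{X'}(\C)\le\delta w_i;\ \calG\big)=0 .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{div} and Lemma \ref{ratio}, $M_{X'}(A_{\rm out})\le CM_X(\C)$, and $M_X(\C)$ has mean one. In the same way,
\begin{equation}\label{ann}
M_{X'}(A_i)\le Cr_i^{-b}M_X(D(x,r_i))
\end{equation}
for $i<L$. On $A_L$, the function $nQ$ is affine up to a bounded error. So the density of $M_{X'}$ is comparable there to a subharmonic function, and the mass of $A_L$ is at most a constant times the mass of $A_L\setminus D(x,r_L/2)$. Thus \eqref{ann} holds for $i=L$ as well.

Now fix $z\in S_0$ and $r=r_i$. By \eqref{palm},
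\begin{multline*}
\bfE_k\big[M_X(D(z,r))e^{-bY_r(z)};\ \calK_X(z)\le K\big]\\
=\bfE_{k+1}\big[e^{-bY_r(z;X')};\ \zeta\in D(z,r),\ \calK_{X'}(z)\le K\big].
\end{multline*}
On the right we have $\calK_X(z)\le K_1=C(1+K)$, by Lemma \ref{good}. Given the unordered configuration, the event $\zeta\in D(z,r)$ then has probability at most $C_Kr^2$. By \eqref{remove} and \eqref{gauss}, the right side is at most
$$C_Kr^{2+b}\,\bfE_{k+1}\big[e^{-bY_r(z)};\calK_X(z)\le K_1\big]\le C_Kr^{2+\beta}.$$
With \ref{G2} and \eqref{ann}, this proves \eqref{upper}.

\smallskip

For \eqref{lower}, let $r=r_i$ and let $y$ be a new point, uniform in $D(\zeta,r)$. On $\calG$ we have $y\in S_1$, and the conditional density of $y$ is at most $r^{-2}\mathbf 1_{D(x,2r)}$. By \ref{G2} and Lemmas \ref{energy} and \ref{good}, the event $\calG\cap\{\calK_X(y)>K'\}$ has small probability when $K'$ is large, uniformly in $i$.

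The function $g=f_{r,x}-f_{r,y}$ satisfies $|\nabla g|\le Cr(|\cdot-x|+r)^{-2}$, so $V(g,g)\le C$. Hence \eqref{gauss} gives
$$\bfP\big(|Y_r(x)-Y_r(y)|>u;\ \calG,\ \calK_X(y)\le K'\big)\le C_{K,K'}e^{-u}.$$
In view of \eqref{remove} and Lemma \ref{good}, it now suffices to bound, for fixed $K''$ and small $\delta$, the probability of the event
$$y\in S_1,\qquad\calK_{X'}(y)\le K'',\qquad M_{X'}(D(y,r))\le\delta r^{2+\beta}e^{bY_r(y;X')}.$$
By \eqref{palm}, this probability is the integral over $y\in S_1$ of the $\bfP_{k-1}$-expectation of $M_X(D(y,r))/(\pi r^2)$ on the corresponding event. By \eqref{gauss} it is at most
$$C\delta r^\beta\sup_{y\in S_1}\bfE_{k-1}\big[e^{bY_r(y)};\calK_X(y)\le K''\big]\le C_{K''}\delta .\qedhere$$
\end{proof}

\section{Proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}}\label{proofs}

\subsection{Uniform integrability}
Let $\beta<2$ and $\theta=(2-\beta)/2$. Apply \eqref{incr} with $l=0$ and a small $t>0$, and sum over $i$. We find that, outside a part of $\calG$ of probability $C_Ke^{-tu}$, we have $W_i\le u+\theta i$ for all $i$. In that case $w_i\le e^{u-\theta i}$. Summing \eqref{upper} over $i$ and using \ref{G1}, we conclude that $M_{X'}(\C)$ is tight under $\bfP_k$, and that
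\begin{equation}\label{short}
\lim_{r\to0}\limsup_{n\to\infty}\bfP_k\big(M_{X'}(D(\zeta,r))>\eps\big)=0\qquad\text{for all }\eps>0 .
\end{equation}
This holds for every $j$. By \eqref{palm},
$$\bfE_k\big[M_X(\C);M_X(\C)>u\big]=\bfP_{k+1}\big(M_{X'}(\C)>u\big),$$
so $M_X(\C)$ is uniformly integrable under $\bfP_k$.

\subsection{Proof of Theorem \ref{T1}}
The mean of $M_X$ is the law of one particle under $\bfP_{k+1}$, which tends to $\sigma$. So the pairs $(h_X,M_X)$ are tight. Pass to a subsequence along which, for every $j$, the pair $(h_X,M_X)$ converges in law under $\bfP_{n+j}$ to a limit $(h,M^j)$, and $\lambda_{n+j+1}/\lambda_{n+j}\to c_j$. By Lemma \ref{ratio}, $c_j\le\kappa^b$.

Under $\bfP_{k+1}$, the point $\zeta$ is uniform among the particles, whose empirical measure tends to $\sigma$. So $(h_X,M_X,\zeta)$ converges to $(h,M^{j+1},x)$, where $x$ has law $\sigma$ and is independent of the rest. By \eqref{div}, \eqref{field} and \eqref{short},
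\begin{equation}\label{rooted}
(h_{X'},M_{X'},\zeta)\longrightarrow\big(h+R_x,\ c_j|\cdot-x|^{-b}M^{j+1},\ x\big)
\end{equation}
in law, where the limiting measure gives no mass to $\{x\}$. Uniform integrability allows us to pass to the limit in \eqref{palm}:
\begin{equation}\label{mecke}
\bfE\int F(h,M^j,x)\,M^j(dx)=\bfE\int F\big(h+R_x,\ c_j|\cdot-x|^{-b}M^{j+1},\ x\big)\,\sigma(dx).
\end{equation}
This holds first for bounded continuous $F$, and then for all measurable $F\ge0$.

Taking $F=M^j(\{x\})$ shows that $M^j$ has no atoms. Taking $F$ independent of $M^j$ and comparing with \eqref{root} gives
$$\bfE[M^j\mid h]=N .$$
Next apply \eqref{mecke} twice, for $j$ and for $j+1$. For $F\ge0$ vanishing when $x=y$, we get
$$\bfE\iint F(h,x,y)\,M^j(dx)M^j(dy)=c_j\,\bfE\iint\frac{F(h+R_x+R_y,x,y)}{|x-y|^b}\,\sigma(dx)\sigma(dy).$$
By \eqref{root}, the same formula holds for $N$, with $\kappa^b$ in place of $c_j$. Neither $M^j\otimes M^j$ nor $N\otimes N$ charges the diagonal. Hence, for every Borel set $A$,
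$$\bfE\big[M^j(A)^2\mid h\big]=c_j\kappa^{-b}N(A)^2\le N(A)^2 .$$
The conditional variance of $M^j(A)$ given $h$ therefore vanishes. Thus $M^j=N$ and $c_j=\kappa^b$. The limit does not depend on the subsequence, and $j=0$ gives the theorem. Q.E.D.

\subsection{Proof of Theorem \ref{T2}}
Part (a) follows from \eqref{rooted} with $j=-1$, since $M^0=N$ is almost surely non-zero.

For (b), let $\beta=2$ and $k=n$. Then $w_i=e^{W_i}$. We work conditionally on $x\in S_0$. Let $t_n$ be the first point at which $B_n$ is maximal. Brownian motion on $[0,1]$ almost surely has a unique maximum point, which lies in $(0,1)$ and has the arcsine law. By Lemma \ref{bm}, $t_n$ converges in law to this point.

Fix $\eps>0$. By the same lemma, there are $\delta>0$ and a finite set $\mathcal T\subset[0,1]$ such that, for large $n$, with probability at least $1-\eps$,
\begin{equation}\label{gap}
\max_{t\in\mathcal T}W_{\lfloor tL\rfloor}\ge\delta\sqrt L+\max\big(\{0\}\cup\{W_i:|i/L-t_n|>\eps\}\big).
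\end{equation}
By Lemma \ref{mass}, Markov's inequality and \ref{G1}, the following hold with probability tending to one:
\begin{gather*}
M_{X'}(A_i)\le L^2e^{W_i}\ \text{ for all }i,\qquad M_{X'}(A_{\rm out})\le L,\\
M_{X'}(\C)\ge L^{-1}\max_{t\in\mathcal T}e^{W_{\lfloor tL\rfloor}} .
\end{gather*}
When \eqref{gap} also holds, $\Pi_n$ gives mass $1-O(L^4e^{-\delta\sqrt L})$ to the union of those $A_i$ with $|i/L-t_n|\le\eps$.

For $i<L$, the points of $A_i$ are at distance $\asymp e^{-i}$ from $\zeta_n$, and $t_n$ is unlikely to be near $1$. Therefore
$$\frac{\log(1/|\zeta^*-\zeta_n|)}{\frac12\log n}-t_n\to0$$
in probability. Letting $r_0\to0$ removes the conditioning and proves (b). Q.E.D.

\subsection{Proof of Theorem \ref{T3}}
Let $\beta<2$. The ratio $Z_{n+1}Z_{n-1}/Z_n^2$ equals $\lambda_n/\lambda_{n-1}$, which tends to $c_{-1}=\kappa^b$.

By \eqref{palm}, the density of $\bfP_n'$ with respect to $\bfP_{n-1}$ is $M_X(\C)$. We have shown that this density is uniformly integrable, and that it converges in law to the positive variable $N(\C)$. This gives contiguity in both directions, and the stated limit of the distance.

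Let $\beta=2$. The proof of Theorem \ref{T2}(b) shows that $M_{X'}(\C)\to\infty$ in $\bfP_n$-probability. So
$$\bfE_{n-1}\min(1,M_X(\C))=\bfE_n\min\big(1,1/M_{X'}(\C)\big)\to0,$$
which says that the distance tends to $1$. Q.E.D.

\section{Concluding remarks}\label{rem}

\subsection{Comparison with earlier results}
For $\beta=1$, Theorem \ref{T1} is a special case of the work of Bourgade, Dubach, Hartung and Keles \cite{BDHK}, who treat all subcritical exponents and prove Fisher--Hartwig asymptotics. Matrices with independent entries are considered in \cite{CL}. For general $\beta$ the closest result is that of \cite{LLZ}, which covers all temperatures but concerns a smoothed field. On the circle, a different exact relation between the $\beta$-ensemble and multiplicative chaos was found in \cite{CN}.

Our proof uses no information about the microscopic limit of the gas. In particular, it does not rely on the existence of a fluid phase, which is the subject of \cite{BL}. The identity \eqref{palm} supplies the first two moments of the limit given $h$, and Lemma \ref{ptol} forces the conditional variance to vanish. The idea of recognizing a chaos by its rooted law is due to Kahane and Peyri\`ere, and is used systematically in \cite{Sh}.

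The change at $\beta=2$ is reminiscent of the freezing of a particle in a log-correlated random potential \cite{CLD}. Here that potential is created by the other particles, at the same temperature. The term $\alpha$ in Lemma \ref{ptol} is the one-body density matrix of the modulus of Laughlin's wave function, which was studied in \cite{GM}.

\subsection{Other exponents}
The exponent $2\beta$ is special because the factor $|p_n(x)|^{2\beta}$ amounts to adding a particle at $x$. For other exponents, one expects the normalization to involve the chemical potential of a foreign charge in the infinite gas. A limit theorem would then have to show that this quantity is not random. We do not know how to do this at all temperatures.

\begin{thebibliography}{99}

\bibitem{A} Y. Ameur, \emph{A localization theorem for the planar Coulomb gas in an external field}, Electron. J. Probab. 26 (2021); arXiv:1907.00923.

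\bibitem{AHM} Y. Ameur, H. Hedenmalm, N. Makarov, \emph{Random normal matrices and Ward identities}, Ann. Probab. 43 (2015).

\bibitem{ALOV} N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant, \emph{Log-concave polynomials II: high-dimensional walks and an FPRAS for counting bases of a matroid}, Ann. of Math. 199 (2024).

\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, \emph{The two-dimensional one-component plasma: quasi-free approximation and fluctuations}, Adv. Theor. Math. Phys. 23 (2019).

\bibitem{Be} N. Berestycki, \emph{An elementary approach to Gaussian multiplicative chaos}, Electron. Commun. Probab. 22 (2017).

\bibitem{BDHK} P. Bourgade, G. Dubach, L. Hartung, A. Keles, \emph{Fisher--Hartwig asymptotics for non-Hermitian random matrices}, arXiv:2512.09123.

\bibitem{BL} J. Boursier, T. Lebl\'e, \emph{Existence of a fluid phase for the two-dimensional one-component plasma}, arXiv:2611.17174.

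\bibitem{BH} P. Br\"and\'en, J. Huh, \emph{Lorentzian polynomials}, Ann. of Math. 192 (2020).

\bibitem{CLD} D. Carpentier, P. Le Doussal, \emph{Glass transition of a particle in a random potential, front selection in nonlinear renormalization group, and entropic phenomena in Liouville and sinh-Gordon models}, Phys. Rev. E 63 (2001).

\bibitem{CN} R. Chhaibi, J. Najnudel, \emph{On the circle, $GMC^\gamma=\varprojlim C\beta E_n$ for $\gamma=\sqrt{2/\beta}$, $(\gamma\le1)$}, arXiv:1904.00578.

\bibitem{CL} G. Cipolloni, B. Landon, \emph{Gaussian multiplicative chaos for i.i.d. matrices}, arXiv:2605.29962.

\bibitem{GM} S. M. Girvin, A. H. MacDonald, \emph{Off-diagonal long-range order, oblique confinement, and the fractional quantum Hall effect}, Phys. Rev. Lett. 58 (1987).

\bibitem{J} K. Johansson, \emph{On fluctuations of eigenvalues of random Hermitian matrices}, Duke Math. J. 91 (1998).

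\bibitem{K} J.-P. Kahane, \emph{Sur le chaos multiplicatif}, Ann. Sci. Math. Qu\'ebec 9 (1985).

\bibitem{LLZ} G. Lambert, T. Lebl\'e, O. Zeitouni, \emph{Law of large numbers for the maximum of the two-dimensional Coulomb gas potential}, Electron. J. Probab. 29 (2024); arXiv:2303.09912.

\bibitem{LS} T. Lebl\'e, S. Serfaty, \emph{Fluctuations of two dimensional Coulomb gases}, Geom. Funct. Anal. 28 (2018); arXiv:1609.08088.

\bibitem{RV} B. Rider, B. Vir\'ag, \emph{The noise in the circular law and the Gaussian free field}, Int. Math. Res. Not. (2007).

\bibitem{RSW} J. Ross, H. S\"uss, T. Wannerer, \emph{Dually Lorentzian polynomials}, arXiv preprint (2023).

\bibitem{SS} E. Sandier, S. Serfaty, \emph{2D Coulomb gases and the renormalized energy}, Ann. Probab. 43 (2015).

\bibitem{Sh} A. Shamov, \emph{On Gaussian multiplicative chaos}, J. Funct. Anal. 270 (2016).

\bibitem{St} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

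\end{thebibliography}

\end{document}
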